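# Positive scalar curvature beyond the index difference

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $d\ge 6$ the index difference $\mathcal R^+(S^d)\to\Omega^{\infty+d+1}\mathsf{KO}$ is not a weak equivalence: it has a kernel on infinitely many homotopy groups. We also prove that on simply connected non-spin manifolds of dimension $d\geq 6$ (assumed nullbordant if $d=8$), the space of positive scalar curvature metrics has infinitely many nonzero homotopy groups. Both results follow from a new constraint which positive scalar curvature imposes on Steenrod operations in families of manifolds.

## 1. Introduction and statement of results

Let $\mathcal R^+(M)$ be the space of metrics of positive scalar curvature (psc) on a closed $d$-manifold $M$. If $M$ is spin and $g_0\in\mathcal R^+(M)$, Hitchin's index difference gives homomorphisms
$$\operatorname{inddiff}_{g_0}:\pi_k(\mathcal R^+(M),g_0)\longrightarrow KO_{k+d+1}.$$
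Botvinnik, Ebert and Randal-Williams [BERW] proved that for $d\ge6$ these are nonzero whenever the target is. Ebert and Randal-Williams [ERW1] extended their method to nontrivial fundamental groups.

These results leave open whether index theory sees everything. For simply connected manifolds this would mean that the index difference is a weak equivalence in the spin case, and that $\mathcal R^+(M)$ is contractible in the non-spin case. The existence theorems of Gromov–Lawson and Stolz point that way. To our knowledge, the literature contains no nontrivial homotopy class in $\mathcal R^+(M)$ for any closed simply connected non-spin $M$ of dimension at least five. We show that both statements are false.

**Theorem A.** *Let $M$ be a closed simply connected spin manifold of dimension $d\ge6$ which admits a psc metric. There is $g_0\in\mathcal R^+(M)$ such that $\operatorname{inddiff}_{g_0}$ has nonzero kernel for infinitely many $k$. For $M=S^d$ one can take the round metric.*

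**Theorem B.** *Let $M$ be a closed simply connected non-spin manifold of dimension $d\ge6$. If $d=8$, assume that $M$ is oriented nullbordant. Then some component of $\mathcal R^+(M)$ has infinitely many nonzero homotopy groups.*

*Remarks.* (i) The proof does not say in which degrees the new classes lie. It makes no claim about $\pi_0$ or about Stolz's concordance groups.

(ii) We use one substantial recent theorem, the spectral width theorem of the preprint [OA2]. It is stated as Theorem 4.1 and used once.

### 1.1. The psc cobordism spectrum

Let $\theta$ be the spin or the oriented tangential structure in dimension $d$. The psc cobordism category of [ERW2] gives a connective spectrum $\mathsf P$ with a forgetful map to $\Sigma\mathsf{MT}\theta$. Define $\mathsf R$ by the cofibre sequence
$$\Sigma^{-1}\mathsf P\longrightarrow\mathsf{MT}\theta\longrightarrow\mathsf R .$$
Up to a shift, the higher homotopy groups of $\mathsf R$ are those of a space of psc metrics (§6.1). Cohomology always has $\mathbb F_2$-coefficients. The Thom class lifts uniquely to $u\in H^{-d}(\mathsf R)$. For a finite set $I\subset\mathbb N$, let $Q_I=\prod_{i\in I}Q_i$ be the product of the Milnor primitives.

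**Theorem C.** *Let $d\ge 6$. For each $n_0$ there is a finite set $I$ of integers greater than $n_0$ such that $Q_Iu=0$.*

The bottom classes of $\mathsf{ko}$ and $H\mathbb Z$ do not have this property, and changing finitely many homotopy groups cannot produce it. Theorems A and B follow from this.

### 1.2. Outline of the proof of Theorem C

The class $u$ counts zeros of a map $\Phi$ from a family of $d$-manifolds to $\mathbb R^q$. In §4 we show that it is supported where a scalar Schrödinger operator, whose potential is built from $\operatorname{scal}$ and $|\Phi|^2$, has a state of low energy.

The main step is §3. There we deform the metrics and add coordinates to $\Phi$, so that only boundedly many disjoint low energy states lie over any ball of a fixed radius. The bound depends on $d$ alone, and in particular not on the dimension of the parameter space. In §5 we deduce that $u$ is supported near linear subspaces of bounded dimension, which forces $Q_Iu=0$. The model is the classical fact that the Steenrod algebra acts freely on the bottom class of $H\mathbb F_2$, whereas long operations vanish on a finite symmetric power of the sphere spectrum.

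We deform metrics by passing to graphs of prescribed mean curvature. This goes back to Schoen and Yau [SY], and was developed for weighted scalar curvature in [OA1, OA2, OA3]; see also [MWXYZ]. From those papers we take the graph identity, the idea of treating many functions one after another, and the terms $A^2/2z+F^2/z-z$ in equation (3.2). We add a further term, which makes a sum of powers of the solutions superharmonic. It costs a divergence, which we absorb in a warped torus. This deformation, the bound it yields, and the link with Steenrod operations are the new ingredients.

## 2. Graph deformations

### 2.1. Conventions

Fix $d\geq 3$. Constants $c,C>0$ depend only on $d$, unless a subscript shows a further dependence.

A *family* is a submersion $E\to Y$ to a compact manifold with corners, whose fibres $E_y$ are $d$-manifolds without boundary. All derivatives are taken along the fibres. A family carries a fibrewise reference metric of uniformly bounded geometry, for which there is a proper function on $E$ with bounded differential.

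A function or tensor is *tame* if it and all its derivatives are bounded and continuous on $E$. For a metric we also require a tame inverse. Maxima on noncompact fibres are understood in the sense of the Omori–Yau principle.

A *stabilised metric* is a metric $g=g_E+\psi^2g_{T^d}$ on the manifolds $E_y\times T^d$, where $g_E$ and $\log\psi$ are tame and $g_{T^d}$ is flat of volume one. Put $n=2d$. Functions are always $T^d$-invariant. Volumes, Laplacians and the scalar curvature $R$ refer to $g$. We have
$$R=R(g_E)-\tfrac{4d}{d+1}\,\psi^{-(d+1)/2}\Delta_{g_E}\psi^{(d+1)/2}.\tag{2.1}$$
For a measure $\mu=e^\phi dV_g$, Perelman's weighted scalar curvature is $S(g,\mu)=R-2\Delta\phi-|d\phi|^2$. With $\operatorname{div}_\mu$ and $\Delta_\mu$ the weighted operators,
$$S(g,e^w\mu)=S(g,\mu)-2\Delta_\mu w-|dw|^2 .$$

**Lemma 2.1.** *Let $\phi$ and $V$ be tame and $\epsilon>0$. Suppose that $V\ge\epsilon$ outside a compact set and that $H=-\Delta_\mu+V\ge\epsilon$ on each fibre. Then there is $v>0$ with $\log v$ tame and $Hv\ge0$.*

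*Proof.* Choose a tame $V^+\ge\epsilon$ equal to $V$ outside a compact set. Put $v=1+H^{-1}(V^+-V)$, so that $Hv=V^+$. Elliptic estimates bound $v$ and its derivatives, and $v\to1$ at infinity in each fibre. Testing against the negative part of $v$ gives $v\geq0$. Then $Hv\ge\epsilon$ and the derivative bounds give a positive lower bound. Continuity in $y$ follows from uniqueness of $v-1$ in $H^1$. ∎

### 2.2. One graph

Given $(g,\mu)$ and a function $z$, put $g'=g+dz^2$ and
$$L=\sqrt{1+|dz|^2},\quad U=\nabla z/L,\quad A=|U|_g,\quad D=-\operatorname{div}_\mu U,\quad \mathrm{II}=-\nabla^2z/L .$$
Let $Q=|\mathrm{II}|_{g'}^2+|d\log L|_{g'}^2$. The Gauss equation and the Jacobi equation for vertical translation give the identities [OA1, §3.1]
$$S(g',\mu)-S(g,\mu)=D^2-2U(D)+Q,\tag{2.2}$$
$$\big(\Delta_{g'}+\langle d\phi,d\,\cdot\,\rangle_{g'}+|\mathrm{II}|_{g'}^2+(\operatorname{Ric}-\nabla^2\phi)(U,U)\big)L^{-1}=L^{-1}U(D).\tag{2.3}$$
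Let $\tau$ be the $g'$-unit vector in the direction of $U$, or any unit vector tangent to $E_y$ if $U=0$. Direct calculation gives
$$\begin{gathered}g'^{-1}=g^{-1}-U\otimes U,\qquad |dz|_{g'}=A,\qquad U(z)=LA^2,\qquad |U|_{g'}=LA,\\ \operatorname{tr}_{g'}\mathrm{II}=D+U(\phi),\qquad U(A^2)=-2A^2\,\mathrm{II}(\tau,\tau),\qquad d\log L=-\mathrm{II}(U,\cdot),\\ \nabla_UU=\nabla'\log L,\qquad \nabla'^2k=\nabla^2k+U(k)\,\mathrm{II}.\end{gathered}\tag{2.4}$$
Treating the cases $A\le1/2$ and $A\ge1/2$ separately, we get $|d\log L|_{g'}\le2A\sqrt Q$.

**Lemma 2.2.** *Let $z_-<z_+$ have tame differential and differ by a constant. Let $P(x,z,A^2)$ be tame, with $\partial_zP\le-\epsilon<0$, on a uniform neighbourhood of the region $z_-\le z\le z_+$. Suppose that $D\le P$ for $z_-$ and $D\ge P$ for $z_+$. Then $D=P$ has a unique solution $z$ between $z_-$ and $z_+$ with $z-z_-$ tame.*

*Proof.* Use the continuity method for $sP+(1-s)(D(z_-)+z_--z)$, with $0\le s\le1$. Strict monotonicity in $z$ gives the comparison principle and invertibility of the linearisation. At a minimum of $L^{-1}$ we have $d(A^2)=0$, so (2.3) bounds $LA^2$ there. Hence the gradient is bounded, and interior elliptic estimates bound all derivatives. Uniqueness gives continuity in $y$. ∎

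### 2.3. Several graphs

Now let $g_\ell=g_{\ell-1}+dz_\ell^2$ for finitely many $\ell$, keeping $\mu$ fixed. Write $\tilde g$ for the last metric, $U_\ell,D_\ell,\dots$ for the quantities of step $\ell$, and $\Sigma=\sum\log L_\ell$. Then
$$\sum_{\ell>i}U_\ell\otimes U_\ell\le g_i^{-1},\qquad g_0\le\tilde g\le e^{2\Sigma}g_0,\qquad\sum A_\ell^2\le2\Sigma.\tag{2.5}$$

**Lemma 2.3.** *For constants $x_\ell$ with $\sum x_\ell^2\le1$,*
$$\Big|\sum x_\ell(\tilde\Delta_\mu z_\ell+D_\ell)\Big|\le C\sum(A_\ell^2+D_\ell^2+Q_\ell).$$

*Proof.* Put $k_j=\sum_{\ell\le j}x_\ell z_\ell$ and $w_j=U_j(k_{j-1})-x_j/L_j$. By (2.4),
$$|dk_j|^2_{g_j}=|dk_{j-1}|^2_{g_{j-1}}+x_j^2-w_j^2,\qquad\nabla_j^2k_j=\sum_{i\le j}w_i\,\mathrm{II}_i .$$
So $|dk_j|_{g_j}\le1$ and $\sum w_j^2\le1$. Let $\Delta_j$ be the $\mu$-Laplacian of $g_j$. Then $\Delta_jk_j-\Delta_{j-1}k_{j-1}+x_jD_j$ equals
$$D_jU_j(k_{j-1})-\langle dk_{j-1},d\log L_j\rangle_{g_j}+x_j\big((1-L_j^{-1})D_j+U_j(L_j^{-1})\big)-\sum_{i<j}w_i\,\mathrm{II}_i(U_j,U_j).$$
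The first three terms are bounded by $CA_j(|D_j|+\sqrt{Q_j})$. By (2.5), $\sum_{j>i}|U_j|^2_{g_i}\le\min(d,\sum A_j^2)$. So the sum over $j$ of the last terms is bounded by $(d\sum A_j^2\sum Q_j)^{1/2}$. ∎

## 3. Separating states of low energy

Fix $\gamma\in(0,1/10)$ so small that, with $\kappa=\frac12+2\gamma$,
$$\tfrac14-x^2+\tfrac3d\,x(1-x)>0\qquad\text{for }0\le x\le\kappa.\tag{3.1}$$
Put $r=2+\gamma$. In §3.1 and §3.2 we are given a stabilised metric $g$, a compact set $K\subset E$ and a continuous function $m:Y\to[0,\infty)$.

### 3.1. Marking the states of small volume

**Lemma 3.1.** *For $B\ge1$ there are finitely many compactly supported tame functions $F_\ell\ge0$, constants $a_\ell>0$ and a tame function $0\le h\le1$ such that:*

1. *$\sum F_\ell^2\le1$, $F_\ell\le C_Ba_\ell$, and $\operatorname{vol}(\{F_\ell\ne0\}\cap E_y)\le2m(y)$;*
2. *$\Delta h\ge\sum|dF_\ell|^2+|dh|^2-1$;*
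3. *with $\mathcal U=\sum F_\ell^2(F_\ell/a_\ell)^{2\gamma/r}$, every $\zeta\in H^1(E_y)$ supported in $K$ which satisfies $\int\zeta^2=1$ and $\int(|d\zeta|^2+\mathcal U\zeta^2)\le B$ has $\operatorname{vol}\{\zeta\neq0\}>m(y)$.*

*Proof.* Consider the pairs $(y,\zeta)$ with $\zeta\geq 0$ supported in $K$, $\int\zeta^2=1$, $\int|d\zeta|^2\le B$ and $\operatorname{vol}\{\zeta\ne0\}\le m(y)$. They form an $L^2$-compact set. Approximate each $\zeta$ by a smooth function, subtract a small constant and take the positive part.

By compactness we obtain finitely many compact sets $K_i$, contained in relatively compact open sets $O_i\subset E$ with fibre volumes at most $2m$, with the following property. Each such $\zeta$ is within $1/100$ in $L^2$ of a unit vector $\zeta'$ supported in some $K_i$, with $\int|d\zeta'|^2\le2B$.

Choose $V_i\ge0$ which vanishes on $K_i$ and is a large constant outside a compact subset of $O_i$. Fix $\epsilon>0$ with $\sum_i\epsilon\le1$, and solve successively
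$$-\Delta H_i+V_iH_i=4B\Big(1-\sum_{j\le i}H_j^2\Big)H_i+\epsilon/H_i .$$
A small positive constant and the constant $2$ are barriers. The equation for $\log H_i$ is strictly monotone, so there is a unique solution with $\log H_i$ tame. For $v=\sum H_i^2$ we get
$$\tfrac12\Delta v\ge\sum|dH_i|^2+4B(v^2/2-v)-1.$$
Hence $v\le3$, and $h=v/20B$ satisfies $\Delta h\ge\sum|dH_i|^2/20B+|dh|^2-1$.

Since $H_i>0$, the operator $-\Delta+V_i+4B(v-1)$ is nonnegative. Thus $\int v\zeta'^2\ge1/2$, and so $\int v\zeta^2\ge2/5$ for all the pairs above.

Take $\eta\geq 0$ smooth, supported in $[-1,1]$, with $\sum_{j\in\mathbb Z}\eta(x+j)^2=1$. For $\ell=(i,j)$ with $-2\le j\le j_0$, put
$$F_\ell=cB^{-1/2}H_i\,\eta(\log H_i+j),\qquad a_\ell=\vartheta e^{-j}.$$
Choose $j_0$ with $\sum_ie^{-2j_0}\le1/10$. If the constants in the $V_i$ are large enough, the maximum principle gives $H_i<e^{-j_0-1}$ outside $O_i$. For small $c$ this proves (1) and (2).

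Finally $\mathcal U\ge c_B\vartheta^{-2\gamma/r}(v-1/10)$. So (3) holds for small $\vartheta$, depending only on $B$ and $d$. ∎

### 3.2. The basic deformation

**Proposition 3.2.** *There are $\beta\in(0,1)$ and $C$, depending only on $d$, with the following property. For each $B\ge1$ there is $\lambda=\lambda(B,d)\in(0,1)$ such that for all $(g,K,m)$ there exist a stabilised metric $g'$, tame functions $\omega$, $\Sigma\ge0$, a continuous function $\mathcal M\ge0$ and a tame map $\Psi=(\Gamma,\chi):E\to\mathbb R^l\times\mathbb R$ with $|\Psi|\le3$, satisfying:*

1. *$R(g')+\beta\ge e^{-2\omega}(R(g)+\beta+\mathcal M)$ and $-\lambda-\Sigma\le\omega\le C\lambda$. On $TE_y$ we have $g\le e^{-2\omega}g'\le e^{2\Sigma}g$.*
2. *With $J=\log(dV_{g'}/dV_g)$ and norms taken in $e^{-2\omega}g'$,*
$$\Sigma+\lambda|d\Psi|^2+\frac{|d\Sigma|^2+|dJ|^2}{\lambda+\Sigma}\le C\mathcal M.$$
3. *If $\zeta\in H^1(E_y)$ is supported in $K\cap\{\chi\le1/2\}$, with $\int\zeta^2dV_g=1$ and $\int(|d\zeta|_g^2+\lambda^{-1}\mathcal M\zeta^2)dV_g\le B$, then $\operatorname{vol}_g\{\zeta\ne0\}>m(y)$.*
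4. *If $x_0\in E_y$ has $|\chi(x_0)|\le1/50$ and $\mathcal M(x_0)\le B\lambda$, then*
$$\operatorname{vol}_g\{x\in E_y:|\Psi(x)-\Psi(x_0)|\le1/25\}\le C_B\,m(y).$$
5. *$\chi\le-1/2$ on the fibres where $m=0$.*

It is essential that the constants in (1) and (2) do not depend on $B$.

*Proof.* **Step 1: the equations.** Apply Lemma 3.1 with a large dimensional multiple of $B$, and put $\mu=e^{-\lambda h}dV_g$. Then
$$S(g,\mu)\ge R+2\lambda\sum|dF_\ell|^2+\lambda|dh|^2-2\lambda .$$
Starting from $g$, we take one graph $z_\ell>0$ for each $\ell$. Let $\sigma$ be a nonincreasing cutoff, equal to $1$ on $[0,5]$ and $0$ on $[6,\infty)$. Let $\iota>0$ be small, with $\iota^2\sum a_\ell^2\le1/2$. Omitting the index $\ell$ where possible, write
$$f=\frac z{\sqrt\lambda\,a},\qquad p=\lambda a^2f^r=z^2f^\gamma,\qquad s_\ell=\frac1\lambda\sum_{i\le\ell}p_i,$$
$$t=\frac{A^2}z,\qquad b=\frac{\lambda(F^2+\iota^2a^2)}z,\qquad e=\kappa\,t\,\frac p{p+A^2}\,\sigma(s_\ell).$$
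The equation for $z_\ell$ is
$$D=t/2+e+b-z.\tag{3.2}$$
With $x=p/(p+A^2)$ we have $z\,\partial_z(t/2+e)\le-t/2+\kappa\sigma t\,x(r-1-rx)\le0$. The constants $f=\iota$ and $f=C_B+1$ are barriers. So Lemma 2.2 gives a solution, and $f\le C_B$.

By uniqueness, $f=\iota$ on fibres where $F=0$. For the same reason $f\to\iota$ with all derivatives at infinity in $E$. Let $s$ be the last of the $s_\ell$ and put $G=(a_\ell f_\ell^{r/2})_\ell$, so that $s=|G|^2$.

**Step 2: the volume of a level set.** Let $\delta\ge4\iota$ and $z_*=\sqrt\lambda a\delta/2$. Test (3.2) against the compactly supported function $\xi=(z^{1+2\gamma}-z_*^{1+2\gamma})_+$. We have
$$\int\xi D\,d\mu=\int U(\xi)\,d\mu\ge(1+2\gamma)\int\xi t\,d\mu\ge\int\xi\,(t/2+e)\,d\mu .$$
So $\int\xi z\,d\mu\le\int\xi b\,d\mu$, which gives $\frac34\int\xi z\,d\mu\le\int\xi\lambda F^2z^{-1}d\mu$. By Lemma 3.1(1),
$$\operatorname{vol}_g(\{f_\ell\ge\delta\}\cap E_y)\le C_{B,\delta}\,m(y).\tag{3.3}$$

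**Step 3: the gain in scalar curvature.** By (2.4),
$$-U(t)=2t\,\mathrm{II}(\tau,\tau)+Lt^2,\qquad-2U(e)=-2\operatorname{div}_\mu(eU)-2eD,$$
$$-2U(b)\ge-2\lambda|dF|_g^2,\qquad 2U(z)=2LA^2 .$$
Put $\widehat{\mathrm{II}}=\mathrm{II}+t\,\tau^\flat\otimes\tau^\flat$. Let $\mathcal G_\ell$ be the change of $S$ in step $\ell$, plus $2\operatorname{div}_{\psi\mu}(eU)+2\lambda|dF|_g^2$. Then (2.2) gives
$$\mathcal G_\ell\ge(t/2+b-z)^2-e^2+|\widehat{\mathrm{II}}|^2+2eU(\log\psi)+(L-1)t^2+|d\log L|^2+2LA^2 .$$
On the torus directions $\widehat{\mathrm{II}}$ is $-U(\log\psi)$ times the identity. Let $\Theta$ be the tensor equal to $e/d$ on $TE_y$ and to $2e/d$ on the torus directions. Since $\operatorname{tr}\widehat{\mathrm{II}}=D+t+U(\phi)$,
$$|\widehat{\mathrm{II}}|^2+2eU(\log\psi)=|\widehat{\mathrm{II}}-\Theta|^2+\tfrac1d\big(3e(t-e)+2e(b-z)+2eU(\phi)\big).$$
Here $\phi=\phi_{\ell-1}=-\lambda h-\sum_{i<\ell}\log L_i$.

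Now use $0\le e\le\kappa t$, the inequality (3.1), $tz=A^2$ and $\sum b_\ell z_\ell\le2\lambda$. Put $X=\sum e_\ell U_\ell$ and
$$\mathcal Q=\lambda|dh|_g^2+\sum\big(Q+Lt^2+b^2+z^2+LA^2\big).$$
Summing over $\ell$ gives
$$S(\tilde g,\mu)+2\operatorname{div}_{\psi\mu}X\ge R+c\,\mathcal Q-C\lambda+\tfrac2d\sum e_\ell U_\ell(\phi_{\ell-1}).\tag{3.4}$$
Note that $\sum D^2+\Sigma+\sum|d\log L|\le C\mathcal Q$ and $|d\Sigma|_{\tilde g}^2\le C\Sigma\mathcal Q$.

**Step 4: error terms.** Call a term *negligible* if it is bounded in absolute value by $C_B\lambda^{1/4}\mathcal Q$. We choose $\lambda$ at the end, so that all negligible terms are absorbed.

Let $\bar e=tp/(p+A^2)$ if $s_\ell\le6$, and $\bar e=0$ otherwise. Then $\bar e\le p/z\le C_B\sqrt p$ and $\bar eA\le t\sqrt p$. Hence
$$\sum\bar e^2\le C_B\lambda,\qquad\sum\bar eA\le C\sqrt{\lambda\mathcal Q}.\tag{3.5}$$
By (2.5), the last sum in (3.4) is bounded by $\lambda|dh|\sum\bar eA+(\sum\bar e^2)^{1/2}\sum|d\log L|$. So it is negligible.

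Differentiating the definition of $e$ gives
$$|U(e)|\le C\bar e\,\big(|\mathrm{II}|+Lt+A\,|ds_{\ell-1}|_{g_{\ell-1}}\big).$$
Where $s_\ell\le6$, Hölder's inequality gives $\lambda|ds_{\ell-1}|\le C_B\sum_{i<\ell}p_i^{3/4}t_i^{1/2}\le C_B\lambda^{3/4}\mathcal Q^{1/4}$. Also $\sum L\bar e^2\le C_B\lambda(1+\mathcal Q)$, because $L\le1+LA^2$. Since $|U(\log\psi)|\le|\mathrm{II}|$, we obtain
$$|\operatorname{div}_{\psi\mu}X|\le C_B\lambda^{1/4}(\mathcal Q^{1/2}+\mathcal Q).$$
Put $\tilde X=\exp(-\Sigma)X$. By (2.5) and (3.5),
$$|\tilde X|_{\tilde g}\le|X|_g\le\min\big(C_B\sqrt\lambda,\ C\sqrt{\lambda\mathcal Q}\big).\tag{3.6}$$
As $1-\exp(-\Sigma)\le\min(1,C\mathcal Q)$, replacing $X$ by $\tilde X$ in (3.4) makes a negligible error.

Finally, $\tilde X\to0$ in $C^1$ at infinity. So we may cut it off to have compact support, with an error of at most $\lambda$.

**Step 5: the function $s$.** Work where $s\le5$, so that $\sigma(s_\ell)=1$ for all $\ell$. Apply Lemma 2.3 with coefficients proportional to $\partial p/\partial z=rp/z$, whose $\ell^2$-norm is at most $C_B\sqrt\lambda$. Up to a negligible error,
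$$\begin{aligned}-\lambda\tilde\Delta_\mu s&\ge\sum\frac{rp}z\big(D-(r-1)t\big)=\sum\frac{rp}z\Big(\gamma t-\kappa t\frac{A^2}{p+A^2}+b-z\Big)\\&\ge c\lambda|dG|^2_{\tilde g}+\lambda\sum F^2f^\gamma-C\sum t^2-C\lambda .\end{aligned}\tag{3.7}$$
Comparing $f$ with $(F/a)^{2/r}$ shows that $\lambda F^2f^\gamma+b^2\ge\lambda F^2(F/a)^{2\gamma/r}$.

Choose a concave function $W$ with $W(x)=x$ on $[0,4]$, constant on $[5,\infty)$. Put $w=c_1\lambda W(s)$, where the dimensional constant $c_1$ is so small that the term $C\sum t^2$ in (3.7) is absorbed by the gain in (3.4). The term $|dw|_{\tilde g}^2\le C_B\lambda\sum A^2$ is negligible. For small $\lambda$ we get
$$S(\tilde g,\exp(w)\mu)+2\operatorname{div}_{\psi\mu}\tilde X\ge R+c\,\mathcal Q+c\lambda W'(s)\big(|dG|_{\tilde g}^2+\mathcal U\big)-C\lambda.\tag{3.8}$$

**Step 6: removing the weight and the divergence.** From here on $e$ denotes the exponential. Put
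$$\omega=\frac{w-\lambda h-\Sigma}{n-1}+C_2\lambda,\qquad g''=e^{2\omega}\tilde g,$$
with $C_2$ chosen below. The conformal change formula gives $e^{2\omega}R(g'')\ge S(\tilde g,e^w\mu)$.

Let $\nu=e^\omega\psi\,dV_{g''}$ and $X''=e^{-2\omega}\tilde X$. By (3.6), $e^{2\omega}\operatorname{div}_\nu X''-\operatorname{div}_{\psi\mu}\tilde X$ is negligible.

Put $a_0=4d/(d+1)$, $\alpha=C_3\lambda$ and $Z=2X''/(a_0\alpha)$. The operator $-\Delta_\nu-\operatorname{div}_\nu Z+|Z|^2$ of the metric $g''$ is nonnegative. So Lemma 2.1 gives $v_0>0$ with $-\Delta_\nu v_0/v_0\ge\operatorname{div}_\nu Z-|Z|^2-1$.

Let $v=v_0^{\alpha}$, and obtain $g'$ from $g''$ by multiplying the radius of the torus by $v^{2/(d+1)}$. By (2.1), with norms in $g''$,
$$R(g')=R(g'')-a_0\frac{\Delta_\nu v}v\ge R(g'')+2\operatorname{div}_\nu X''-\frac{4|X''|^2}{a_0\alpha}+\frac{a_0(1-\alpha)}\alpha|d\log v|^2-a_0\alpha .$$
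By the second bound in (3.6), the term $|X''|^2$ is absorbed by $c\,\mathcal Q$ if $C_3$ is a large dimensional constant. Put
$$\mathcal M=c\,\Big(\mathcal Q+\lambda W'(s)\big(|dG|_{\tilde g}^2+\mathcal U\big)+\lambda^{-1}|d\log v|_{\tilde g}^2\Big).$$
For small $c$ and $\lambda$ we have shown that $e^{2\omega}R(g')\ge R+2\mathcal M-C\lambda$. Here $C$ is independent of $C_2$ as long as $C_2\lambda\le1$.

Now $e^{2\omega}\beta\ge\beta(1+2C_2\lambda-\lambda-\Sigma)$. Choose $\beta$ with $\beta\Sigma\le\mathcal M$, then $C_2$ large, and then $\lambda$ small. This proves (1).

**Step 7: the map $\Psi$.** Put $\Gamma=\eta(s)G$, where $\eta$ is a cutoff equal to $1$ on $[0,2]$ and $0$ on $[4,\infty)$. Let $\chi\le2$ be a nondecreasing function of $s$, equal to $s-1$ for $s\le2$ and constant for $s\geq4$.

Then (5) holds by the choice of $\iota$. Since $J=n\omega+\Sigma+\frac{2d}{d+1}\log v$ and $|ds|^2\le4s|dG|^2$, (2) follows from the definition of $\mathcal M$. Where $\chi\le1/2$ we have $\mathcal U\le C\mathcal M/\lambda$, so Lemma 3.1(3) gives (3).

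For (4), note that $\Gamma=G$ on the set in question, and that $\sum a^2f^2=\sum z^2/\lambda\le CB$ at $x_0$. Choose $\delta$, depending only on $B$ and $d$, so that the indices with $f_\ell(x_0)<4\delta$ contribute at most $1/10$ to $|G(x_0)|^2$. We may take $\iota\le\delta/4$.

If $f_\ell(x_0)\ge4\delta$ and $f_\ell(x)<\delta$, then $G_\ell(x)\le G_\ell(x_0)/2$. Therefore $|G(x)-G(x_0)|\le1/25$ implies
$$\sum_\ell G_\ell(x_0)^2\,\mathbf 1_{\{f_\ell\ge\delta\}}(x)\ge\tfrac12 .$$
Integrating over $x$ and using (3.3) proves (4). ∎

### 3.3. Iteration

Put $C_0=4d+7$, $C_1=100C_0$ and $\rho=4\sqrt{C_1}$. A *controlled pair* $(g,\Phi)$ consists of a stabilised metric and a proper map $\Phi:E\to\mathbb R^q$ with tame differential, such that $R+\beta\ge2|d\Phi|^2$. Its potential is
$$V_\Phi=\tfrac12(R+\beta)+\frac{C_1|\Phi|^2}{C_1+|\Phi|^2}.$$
Call $y\in Y$ *active for $\Phi$* if there is $\zeta\in H^1(E_y)$ with
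$$\int\zeta^2=1,\qquad\int\big(4|d\zeta|^2+V_\Phi\zeta^2\big)\le C_0 .\tag{3.9}$$
Such a $\zeta$ has mass at least $49/50$ in $\{|\Phi|\le\rho/4\}$. The active set is closed, by Rellich's theorem and because $V_\Phi>C_0$ outside a compact set. Let $\mathbb B\subset\mathbb R^q$ be the closed ball of radius $4\rho$.

**Theorem 3.3.** *There are $\mathcal N$ and $R_1$, depending only on $d$, with the following property. Let $(g_0,\Phi_0)$ be a controlled pair and $K=\{|\Phi_0|\le5\rho\}$. Let $\alpha:Y\to[0,1]$ be smooth, with $R(g_0)\ge R_1$ on the part of $K$ over $\{\alpha<1\}$.*

*Then there are a cube $\Lambda\subset\mathbb R^l$ and a controlled pair $(g,\Phi)$ on $E\times\Lambda\to Y\times\Lambda$, with $\Phi=(\Phi_0,\alpha\Psi+\tau)$ for a tame $\Psi$ and a smooth $\tau:\Lambda\to\mathbb R^l$, such that:*

1. *on the two faces of $\Lambda$ in the $i$th direction, the $i$th coordinate of $\tau$ is respectively greater than $\sup|\Psi|+5\rho$ and less than its negative;*
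2. *for each point of $Y\times\Lambda$, the set of $v\in\mathbb B$ such that this point is active for $\Phi-v$ is covered by $\mathcal N$ balls of radius $\rho$ with centres in $\mathbb B$.*

*Proof.* We choose first $T$ and then $B$, both depending only on $d$. Let $\lambda=\lambda(B,d)$ and $k=\lceil T/\lambda\rceil$.

Apply Proposition 3.2 $k$ times, obtaining $g_1,\dots,g_k$. Before step $i$, adjoin a real parameter $t_i$. Use a function $m_i(t_i)$ which vanishes for $t_i\le0$, and which exceeds all fibre volumes of $K$ in $g_{i-1}$ for $t_i\ge1$. After step $i$, adjoin a parameter $\xi_i$ in the target of $\Gamma_i$.

Let $\tau_0:\mathbb R\to\mathbb R$ be smooth, nondecreasing and surjective, with zero set $[0,1]$. Put
$$P_i=\alpha\Psi_i+(\xi_i,\tau_0(t_i)),\qquad\Phi=\big(\Phi_0,\sqrt{c\lambda}\,P_1,\dots,\sqrt{c\lambda}\,P_k\big),\qquad g=g_k .$$
Since $|\Psi_i|\le3$, the parameter intervals can be fixed in advance so that (1) holds.

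Let $\varrho_i=\exp(-2\sum_{j\ge i}\omega_j)\ge c_T$ and $\Xi=\sum\Sigma_i$. Proposition 3.2(1) gives
$$R(g)+\beta\ge\varrho_1(R(g_0)+\beta)+\sum\varrho_i\mathcal M_i.\tag{3.10}$$
Proposition 3.2(1), (2) and the Cauchy–Schwarz inequality give
$$\lambda|d\Psi_i|_g^2\le C\varrho_i\mathcal M_i,\qquad|d\Xi|_g^2+\Big|\sum_{j\ge i}dJ_j\Big|_g^2\le C(T+1+\Xi)(R(g)+\beta).\tag{3.11}$$
So $(g,\Phi)$ is controlled for a small dimensional $c$. Also $\Xi\le C_T(R(g)+\beta)$. If $R_1$ is large in terms of $T$, then (3.10) shows that there are no active points where $\alpha<1$.

Now fix a parameter with $\alpha=1$. Suppose it is active for $\Phi-v_1,\dots,\Phi-v_N$, where the $v_j\in\mathbb B$ have mutual distances at least $\rho$. It suffices to bound $N$.

Take functions as in (3.9), cut them off using $|\Phi-v_j|$ and $\Xi$, and normalise. By (3.10) and (3.11) we get unit vectors $\zeta_j$, supported in the disjoint sets $\{|\Phi-v_j|<\rho/2,\ \Xi\le C_T\}\subset K$, with
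$$\int\Big(|d\zeta_j|^2+\big(R(g)+\beta+\textstyle\sum_i\mathcal M_i\big)\zeta_j^2\Big)dV_g\le C_T .$$
On these sets all the $g_i$ are comparable on $TE_y$, and $\varrho_i\le C_T$.

On these sets we also have $|\Phi|\le5\rho$, so $\frac1k\sum_i|P_i|^2\le25\rho^2/cT$. Choose $T$ to make this at most $10^{-8}$. For each $j$, at least half of the indices $i$ then satisfy
$$\int|P_i|^2\zeta_j^2\,dV_g\le4\cdot10^{-8},\qquad\int\mathcal M_i\zeta_j^2\,dV_g\le C_T\lambda .$$
So some $i$ does this for at least $N/2$ values of $j$. Fix this $i$, and consider only those $j$.

Multiply $\zeta_j$ by $(dV_g/dV_{g_{i-1}})^{1/2}$, and by a cutoff which is $1$ for $|P_i|\le1/100$ and $0$ for $|P_i|\ge1/50$. Normalise the result $\zeta_j'$ in $L^2(g_{i-1})$. By (3.11),
$$\int\big(|d\zeta_j'|^2_{g_{i-1}}+\lambda^{-1}\mathcal M_i\zeta_j'^2\big)dV_{g_{i-1}}\le C_T .$$
There is also a point $x_0$ with $|P_i(x_0)|\le1/100$ and $\mathcal M_i(x_0)\le C_T\lambda$. None of the constants $C_T$ depends on $B$, so we can choose $B$ larger than all of them.

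Proposition 3.2(5), applied at $x_0$, excludes $t_i\le0$. Hence $\chi_i\le1/50$ on the supports of the $\zeta'_j$, and by 3.2(3) each of these has volume greater than $m_i$. This excludes $t_i\ge1$. So $\tau_0(t_i)=0$ and $|\chi_i(x_0)|\le1/100$. By 3.2(4), the union of the disjoint supports has volume at most $C_Bm_i$. Therefore $N\le2C_B$. ∎

## 4. The zero class and its support

### 4.1. Admissible families

Let $\Phi:E\to\mathbb R^q$ be proper, and let $Y_0=Y_1\cup Y_2$ with $Y_1,Y_2\subset Y$ open. Call $\Phi$ *admissible* if

- on each fibre over $Y_1$, some coordinate of $\Phi$ has absolute value at least $1$ everywhere;
- over $Y_2$, the last $q-1$ coordinates of $\Phi$ are smooth, and locally constant on fibres.

The *zero class* $u(\Phi)\in H^{q-d}(Y,Y_0)$ is defined as follows. Its value on a smooth relative cycle is the parity of the number of solutions of $\Phi=w$ over that cycle, for a generic small $w$. (Smooth $\Phi$ first if necessary.)

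By Sard's theorem there are no solutions over a chain in $Y_0$ of dimension less than $q-1$. So this number depends only on the homology class, and it is invariant under admissible homotopies.

### 4.2. A degree obstruction

**Theorem 4.1** ([OA2, Theorem 1.1]). *For $q\ge4$ there is $C_q$ such that every connected complete Riemannian $q$-manifold without boundary with $-4\Delta+\operatorname{scal}\ge1$ admits a continuous map to a simplicial complex of dimension at most $q-2$, all of whose fibres have diameter at most $C_q$.*

No orientability is assumed. We need a local consequence.

**Lemma 4.2.** *For $q\ge4$ there is $r_q$ with the following property. Let $Z$ be a compact weighted $q$-manifold with $S\ge1$. If $r\geq r_q$, then every $1$-Lipschitz map $f:(Z,\partial Z)\to(B^q_r,\partial B^q_r)$ has even degree.*

*Proof.* Extend the metric and the weight to a closed manifold $Z'\supset Z$. Choose $h:Z'\to[-3,3]$ with $|dh|\le1/4$, equal to $-3$ on $\{|f|\le r/2\}$ and to $3$ outside $\{|f|\le3r/4\}$. Let $\eta$ be an odd function with $0<\eta'\le1+\eta^2$. We can make $\eta(2)$ as large as we wish. For $H\ge1$ solve
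$$D=\eta(h+e^{-z}-z/H),\qquad-2\le z\le5H,$$
using Lemma 2.2.

On any smooth domain there is a function $b\ge0$ which tends to infinity at the boundary and has bounded $D(b)$: take the reciprocal of the distance near the boundary. For $\eta(2)$ large, comparison gives $z\le b$ on a fixed domain in $\{h=-3\}$, and $z\ge H-b$ on a fixed domain in $\{h=3\}$. So as $H\to\infty$, the solutions stay bounded on $\{|f|\le r/3\}$ and tend to infinity outside the interior of $Z$.

The function $D$ is bounded independently of $H$. Hence so is the weighted Laplacian of $z$ occurring in (2.3), which equals $-D/L$. On $\{z\le T\}$, the $z$-derivative of the right side of our equation has a negative upper bound independent of $H$. Evaluating (2.3) at a positive maximum of $(T-z)L$ therefore bounds this function independently of $H$.

A subsequence thus converges to a continuous $z:Z'\to(-\infty,\infty]$ which is smooth on $\Omega=\{z<\infty\}\subset Z$. The metric $g+dz^2$ on $\Omega$ is complete. By (2.2) it has $S\ge1+\eta^2-\eta'/2\ge1/2$, so $-4\Delta+\operatorname{scal}\ge1/2$.

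Apply Theorem 4.1 to the components of $\Omega$. On the compact set $\{|f|\le r/3\}$, the map $f$ is then within $2C_q+1$ of a map which factors through a piecewise linear map on a $(q-2)$-complex. For large $r$ its degree is therefore zero mod $2$. ∎

### 4.3. The support of the zero class

**Proposition 4.3.** *Let $(g,\Phi)$ be controlled and admissible, with $q\ge4$. If the open set $O\subset Y$ has no active points, then $u(\Phi)$ restricts to zero in $H^{q-d}(O,O\cap Y_0)$.*

*Proof.* By Thom's theorem it suffices to evaluate on smooth maps $(N,\partial N)\to(O,O\cap Y_0)$ from compact $(q-d)$-manifolds. Pull back the family to $N$, and subtract a small generic vector from $\Phi$. By admissibility and properness there is $\delta\in(0,1)$ such that, on each component of each fibre over $\partial N$, some coordinate of $\Phi$ has absolute value at least $2\delta$ everywhere.

We have $-4\Delta+V_\Phi\ge C_0-1$ on every fibre. Lemma 2.1 gives $v>0$ with $(-4\Delta+V_\Phi)v\ge(C_0-2)v$. For $\mu=v^2dV$ this yields
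$$S\ge|d\Phi|^2-|\Phi|^2+C_0-3 .$$
For large $H$, solve successively the equations $D_i=2(\Phi_i-f_i)$ for $z_i=Hf_i$, where $1\le i\le q$. Translates of $H\Phi_i$ are barriers. By (2.2) and (2.5), the last metric satisfies
$$\tilde S\ge S+4|\Phi-f|^2-4\sqrt d\,|d\Phi|_g .$$
On $\{|f|\le1\}$ this is at least $C_0-5-4d=2$. Moreover $f$ is $1/H$-Lipschitz on the fibres.

The difference $f-\Phi$ is bounded. By comparison with constants, each bound $\pm\Phi_i\ge2\delta$ on a component passes to $f_i$. So $\{|f|\le\delta\}$ is compact and lies over the interior of $N$, and the mod $2$ degree of $f$ there is $\langle u(\Phi),[N]\rangle$.

Replace the torus factor by the additional weight $\psi^d$, which does not decrease $\tilde S$. Approximate the data near $\{|f|\le\delta\}$ by data smooth in all variables. Choose a horizontal distribution, and give it a very large multiple of a metric on $N$. The weighted scalar curvature of the resulting $q$-manifold and the Lipschitz constant of $f$ converge to their fibrewise values. For large $H$, Lemma 4.2 shows that the degree is even. ∎

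## 5. Vanishing of Milnor operations

**Theorem 5.1.** *There is $\eta=\eta(d)>0$, and for each $n_0$ a finite set $I=I(d,n_0)$ of integers greater than $n_0$, with the following property.*

*Let $E\to Y$ be a submersion with $d$-dimensional fibres over a compact manifold, and let $\Phi_0:E\to\mathbb R^j$ be smooth and proper, with $j\geq4$. Suppose that over a collar of $\partial Y$:*

- *the last $j-1$ coordinates of $\Phi_0$ are locally constant on fibres;*
- *there is a fibrewise metric $h$ with $\operatorname{scal}\ge1$ and $|d\Phi_0|+|\nabla^2\Phi_0|\le\eta$ on $\{|\Phi_0|\le1\}$.*

*Then $Q_Iu(\Phi_0)=0$ in $H^*(Y,\partial Y)$.*

*Proof.* **Step 1: a controlled pair.** Shrink the collar slightly. Extend $h$ from $\{|\Phi_0|\le1\}$ over the collar to a fibrewise metric on $E$ of uniformly bounded geometry, for which $d\Phi_0$ is tame. A sufficiently fast growing conformal factor achieves this [MN].

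Let $\chi$ be a fixed cutoff function of $|\Phi_0|$, equal to $1$ for $|\Phi_0|\le1/2$ and $0$ for $|\Phi_0|\ge1$. Let $\alpha':Y\to[0,1]$ be supported in the collar and equal to $1$ near $\partial Y$. Put
$$g_0=R_1^{-1}(\epsilon+\alpha'\chi)^{-2}h+g_{T^d}.$$
If $\eta$ is small in terms of $d$, and $\epsilon$ is small, the conformal change formula gives $R(g_0)\ge-\beta/2$ and $|d(10\rho\Phi_0)|^2\le\beta/4$. Also $R(g_0)\ge R_1$ where $\alpha'=1$ and $|\Phi_0|\le1/2$.

Apply Theorem 3.3 to $(g_0,10\rho\Phi_0)$, with $\alpha=0$ near $\partial Y$ and $\{\alpha<1\}\subset\{\alpha'=1\}$. Let $Y'=Y\times\Lambda$, and let $Y_0'$ be a thin open collar of its boundary.

The map $\Phi-v$ is admissible over $(Y'\times\mathbb B,Y_0'\times\mathbb B)$. Scaling $\Psi$ to zero is an admissible homotopy, by 3.3(1). So its zero class $u'$, of degree $q-d$, is the product of $u(\Phi_0)$ with the generator of $H^l(\Lambda,\partial\Lambda)$. It suffices to show that $Q_Iu'=0$.

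**Step 2: subspaces of bounded dimension.** For $y\in Y'$, let $Z_y\subset\mathbb B$ be the set of $v$ for which $y$ is active for $\Phi-v$. These sets form a closed subset of $Y'\times\mathbb B$. So, locally in $y$, they are covered by $\mathcal N$ fixed balls of radius $2\rho$.

Form the operator $\sum x\otimes x$, summed over the centres of these balls, and patch by a partition of unity. This gives a continuous family of positive semidefinite operators $\mathcal A_y$ on $\mathbb R^q$ with
$$\operatorname{tr}\mathcal A_y\le16\rho^2\mathcal N,\qquad\langle\mathcal A_yx,x\rangle\ge(\langle z,x\rangle-2\rho)_+^2\quad\text{for }z\in Z_y,\ |x|=1 .$$
At most $N=32\mathcal N$ eigenvalues are at least $\rho^2/2$.

Choose distinct $\vartheta_0,\dots,\vartheta_N\in[\rho^2/2,\rho^2]$. The open sets $O_i=\{y:\vartheta_i\notin\operatorname{spec}\mathcal A_y\}$ cover $Y'$. Over $O_i$, the eigenspaces for eigenvalues above $\vartheta_i$ form a bundle $W_i$ of rank at most $N$. The set $Z_y$ lies within $3\rho$ of $W_i$, and on intersections the $W_i$ are nested.

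Let $\mathcal C_i=\{(y,v)\in O_i\times\mathbb B:\operatorname{dist}(v,W_i)>3\rho\}$ and $\mathcal C=\bigcup\mathcal C_i$. By Proposition 4.3, $u'$ lifts to the cohomology $\mathcal H$ of the cochains on $Y'\times\mathbb B$ which vanish on both $\mathcal C$ and $Y_0'\times\mathbb B$.

The Mayer–Vietoris spectral sequence gives $\mathcal H$ a filtration of length $N+1$ by Steenrod submodules. Its quotients are subquotients of sums of suspensions of the modules
$$H^*(O,O\cap Y_0')\cdot U_{W^\perp}.\tag{5.1}$$
Here $O$ is a component of an intersection of the $O_i$, the bundle $W$ is the largest of the corresponding $W_i$, and $U_{W^\perp}$ is the Thom class of its complement in $\mathbb R^q$.

**Step 3: the operations.** The $Q_i$ are commuting derivations, and they kill squares. For a class $x$ of degree one, both $Q_ix$ and the formal expression $Q_i(x^{-1})$ are squares.

It follows that $Q_I$ kills any class of degree less than $|I|$ in the cohomology of a pair of spaces, since relations on such a class are detected on a product of classes of degree one. By the splitting principle it also follows that $Q_IU_{W^\perp}=0$ if $|I|>\operatorname{rank}W$. Hence $Q_I$ kills all elements of (5.1) of degree at most $q+e$, provided $|I|>e+2N$.

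Choose disjoint nonempty sets $I_0,\dots,I_N$ of integers greater than $n_0$ inductively, with
$$|I_s|>2N+\sum_{t<s}\deg Q_{I_t}.$$
Each $Q_{I_s}$ in turn moves the lift of $u'$ one step down the filtration. So $I=\bigcup I_s$ kills it, and $I$ depends only on $d$ and $n_0$. ∎

## 6. Proof of the main theorems

### 6.1. Recollections on the psc cobordism category

Let $d\ge6$. In the spin case put $M_\theta=S^d$. In the oriented case let $M_\theta$ be the nontrivial linear $S^{d-2}$-bundle over $S^2$. We use the following known results.

**(a)** [ERW2] Let $\mathcal P$ be the category of $d$-dimensional psc $\theta$-cobordisms which are $2$-connected relative to their outgoing boundary. Disjoint union makes $B\mathcal P$ an infinite loop space $\Omega^\infty\mathsf P$. Forgetting the metric gives an infinite loop map $B\mathcal P\to\Omega^{\infty-1}\mathsf{MT}\theta$.

The loop space of its homotopy fibre is the space of stable metrics in $\mathcal R^+(N\times[0,1])_{g,g}$, which is a union of components. Here $N$ has $2$-connected structure map, and $g$ bounds a right-stable metric in the sense of [ERW1]. In the spin case the index difference is an infinite loop map for this structure.

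We take $N=\partial V$, where $V$ is $D^d$ or the nontrivial $D^{d-2}$-bundle over $S^2$. Gluing on two copies of $V$ with a right-stable metric [ERW1] identifies $\mathcal R^+(N\times[0,1])_{g,g}$ with $\mathcal R^+(M_\theta)$. So for a suitable $g_0$, round in the spin case,
$$\pi_k(\mathcal R^+(M_\theta),g_0)\cong\pi_{k+1}(\mathsf R)\qquad(k\ge1).\tag{6.1}$$

**(b)** [EW, Theorems A and B] For $M$ as in Theorem A or Theorem B, $\mathcal R^+(M)\simeq\mathcal R^+(M_\theta)$. In the nullbordant case this is already the surgery invariance theorem of Chernysh and Walsh.

**(c)** [GRW] Maps from a manifold $Y$ to $\Omega^{\infty-j}\mathsf{MT}\theta$ classify submersions $E\to Y$ with $d$-dimensional $\theta$-fibres, together with a map $\Phi_0:E\to\mathbb R^j$ which is proper over $Y$. The classification is up to concordance, and it also holds relative to the boundary. The Thom class pulls back to the zero class.

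### 6.2. Proof of Theorem C

Let $I$ be as in Theorem 5.1. Every mod $2$ homology class of $\mathsf R$ is represented, for large $j$, by a map from a compact manifold
$$(Y,\partial Y)\longrightarrow(\Omega^{\infty-j}\mathsf{MT}\theta,\ \Omega^{\infty-(j-1)}\mathsf P).$$

In Segal's model for the delooping, the map on $\partial Y$ is homotopic to a smooth family of the following data:

- a chain of composable psc cobordisms;
- barycentric weights $t_i$ on its objects;
- a locally constant label in $\mathbb R^{j-1}\cup\{\infty\}$.

Scale the metrics so that $\operatorname{scal}\ge1$. Lengthen the cylinder at the $i$th object by $Ht_i$. Define a height function with range $[-2,2]$, which is constant between the cylinders and increases by $4t_i$ along the $i$th one, following a fixed smooth profile. Its first two derivatives are $O(1/H)$.

Keep the part with height in $(-2,2)$ and finite label. Identify $(-2,2)$ with $\mathbb R$ by a diffeomorphism which is the identity near $[-1,1]$. The height and the label now define $\Phi_0$ over $\partial Y$, and this family represents the forgetful map. By (c) it extends over $Y$. For large $H$ it satisfies the hypotheses of Theorem 5.1.

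The pullback of $u$ is $u(\Phi_0)$. To see this, take a relative cycle of dimension $j-d$. Over its boundary the labels miss a generic point, so they can be pushed radially to $\infty$. After this both classes count zeros, by (c).

Thus $Q_Iu$ vanishes on every homology class of $\mathsf R$, and so it is zero. ∎

### 6.3. Proof of Theorems A and B

Let $\mathscr A$ be the Steenrod algebra, and $\mathscr A_n$ the subalgebra generated by $Sq^1,\dots,Sq^{2^n}$. Call an $\mathscr A$-module *boundedly presented* if it has generators and relations in finitely many degrees. Equivalently, it is $\mathscr A\otimes_{\mathscr A_n}M_0$ for some $n$, with $M_0$ concentrated in finitely many degrees. No finite generation is assumed. The following is a variant of standard facts about spectra with finitely presented cohomology [Ma, MR].

**Lemma 6.1.** *Spectra with boundedly presented cohomology are closed under cofibres and extensions. They include the connective covers of $\mathsf{KO}$ and all spectra with finitely many nonzero homotopy groups. They do not include $\mathsf R$.*

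*Proof.* A map of boundedly presented modules is induced from some $\mathscr A_n$, over which $\mathscr A$ is free. So the class is closed under kernels and cokernels, and it is clearly closed under extensions.

Any Eilenberg–Mac Lane spectrum is the cofibre of a map between wedges of copies of a suspension of $H\mathbb Z$. The cohomology of such a wedge is $\mathscr A/\mathscr ASq^1$ tensored with a vector space. The cohomology of a connective cover of $\mathsf{KO}$ is cyclic and finitely presented [St].

Suppose that $H^*(\mathsf R)=\mathscr A\otimes_{\mathscr A_n}M_0$. As $u$ is nonzero and of lowest degree, there is a module map to a shift of $\mathscr A\otimes_{\mathscr A_n}\mathbb F_2$ sending $u$ to $1$. The exterior algebra on the $Q_i$ with $i>n$ acts freely on this element [Ma]. This contradicts Theorem C. ∎

*Proof of Theorem B.* The spectrum $\mathsf R$ is bounded below. By Lemma 6.1 it has infinitely many nonzero homotopy groups. Now use (6.1) and (b). ∎

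*Proof of Theorem A.* First let $M=S^d$, and suppose that the index difference is injective in all large degrees. By (a), for large $k$ we have a spectrum map
$$\tau_{\ge k}\Sigma^d\mathsf R\longrightarrow\tau_{\ge k}\mathsf{KO}\tag{6.2}$$
which is injective on homotopy groups. By [BERW] its cokernels are finite, and they vanish in degrees not divisible by $4$.

Take $k\equiv1\pmod 8$, so that (6.2) is an isomorphism in the bottom degree. If some cokernel had even order, the lowest such would give a mod $2$ cohomology class on the cofibre. Its pullback to $\tau_{\ge k}\mathsf{KO}$ would be nonzero on a homotopy class above the bottom degree. This is impossible, because $H^*(\tau_{\ge k}\mathsf{KO})$ is generated over $\mathscr A$ by its bottom class [St].

So (6.2) is a $2$-local equivalence. By the first two assertions of Lemma 6.1, $H^*(\mathsf R)$ is then boundedly presented, which contradicts the third.

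For general $M$, use (b) to choose $g_0$ in the component corresponding to that of the round metric. Suppose that $\operatorname{inddiff}_{g_0}$ is injective in degree $k\geq 1$. Then $\pi_k\mathcal R^+(S^d)$ is isomorphic to a subgroup of $KO_{k+d+1}$. The index difference of the sphere is nonzero whenever its target is, so it is injective in degree $k$ too. We have just shown that this fails for infinitely many $k$. ∎
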